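\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\cC}{{\cal C}}
\newcommand{\cF}{{\cal F}}
\newcommand{\cA}{{\cal A}}
\newcommand{\cH}{{\cal H}}
\newcommand{\cX}{{\cal X}}
\newcommand{\ba}{{\bf a}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\Alt}{\operatorname{Alt}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\pf}{\noindent{\bf Proof}. }
\newcommand{\epf}{\hfill$\square$\medskip}

\begin{document}

\title{Cluster bi-Grassmannian polylogarithm cocycles}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\tableofcontents

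\begin{abstract}
The Grassmannian $n$-logarithm is a function of $2n$ vectors in an $n$-dimensional space which satisfies two $(2n+1)$-term equations. Goncharov conjectured that its symbol, taken modulo products, extends to a cocycle on the bi-Grassmannian.

\vskip 2mm
For every $n$ we construct a cocycle of a finer kind. It has integer coefficients, it involves no skew-symmetrization, and products are retained. In each of its terms all Pl\"ucker coordinates are strongly separated, and so lie in one cluster. Such a cocycle is unique up to a scalar and a coboundary, and it lifts to framed variations of Hodge-Tate structures. Skew-symmetrizing it proves Goncharov's conjecture, with an explicit rational factor in the normalization of the last component.

\vskip 2mm
We also determine all strongly separated integrable symbols on all generic Grassmannians. In weight $n$ they are generated by the pull backs of a single symbol, and the two $(2n+1)$-term equations give all relations.
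\end{abstract}

\section{Introduction and main results}

\subsection{Separated symbols and the cluster $n$-logarithm}

\paragraph{Configurations and symbols.}
Let $X$ be a linearly ordered set with $N=p+q$ elements. Denote by $G_p^q$ the space of generic configurations $(l_x)_{x\in X}$ of vectors in a $p$-dimensional complex vector space. Forgetting the $i$-th vector, and projecting along it, we get maps $A_i:G_p^q\to G_p^{q-1}$ and $B_i:G_p^q\to G_{p-1}^q$. Set
$$
A^*:=\sum_{i=1}^N(-1)^{i-1}A_i^*,\qquad B^*:=\sum_{i=1}^N(-1)^{i-1}B_i^*.
$$
These are anticommuting differentials.

A $p$-element subset $I\subset X$ provides a determinant $\Delta_I$, with the columns in increasing order. Let $W$ be the free abelian group on the {\it letters} $(I)$, and $V\subset W$ the subgroup of elements whose coefficients add up to zero. The map $(I)\mapsto\Delta_I$ identifies $V$ with ${\cal O}(G_p^q)^*/\C^*$. A {\it symbol} of weight $n$ is an element of $V^{\otimes n}$. It is a linear combination of {\it words} $(I_1)\otimes\dots\otimes(I_n)$. It is {\it integrable} if it is killed, modulo torsion, by the projection of any two consecutive factors to $K_2$ of the function field modulo constants \cite[Definition 3.1]{G}. We write unions of disjoint sets by juxtaposition, so that $Ju=J\cup\{u\}$, and denote intervals of integers by $[a,b]$.

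Goncharov \cite[Theorems 1.1, 1.3, 4.2, 4.3]{G} constructed a multivalued function on $G_n^n$ whose symbol is a multiple of
\begin{equation}\label{In}
{\rm I}_n:=\Alt_{2n}\Bigl(([1,n])\otimes([2,n+1])\otimes\dots\otimes([n,2n-1])\Bigr).
\end{equation}
Here $\Alt_N$ is the signed sum over all $N!$ permutations. He proved that $A^*{\rm I}_n=B^*{\rm I}_n=0$, and that the function obeys these equations up to constants. We work in the following much smaller class of symbols.

\begin{definition}
Write $I\prec J$ if every element of $I\setminus J$ is less than every element of $J\setminus I$. A word $(I_1)\otimes\dots\otimes(I_n)$ is {\rm separated} if $I_s\prec I_t$ for all $s<t$. A symbol is separated if all its words are. We denote by $\cC_n(G_p^q)$ the group of separated integrable symbols of weight $n$.
\end{definition}

The relation $\prec$ is the strong separation of Leclerc and Zelevinsky \cite{LZ}. It implies weak separation. So by \cite{OPS} the letters of a separated word belong to one cluster of the Grassmannian.

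\paragraph{The cluster $n$-logarithm.}
Let $\Lambda(X)$ be the exterior algebra generated by $X$, and $e_U$ the increasing product of the elements of $U\subset X$. Let $p=q=n$, and $m=n-1$. Write
$$
X=L\sqcup\{u,v\}\sqcup M,\qquad L<u<v<M,\qquad |L|=|M|=m.
$$
A {\it path} $\kappa$ is a sequence of sets $L=J_0,J_1,\dots,J_m=M$, where $J_s=J_{s-1}-x_s+y_s$ with $x_s\in L$, $y_s\in M$. Its sign is defined by $uv\,x_1y_1\cdots x_my_m=\sgn(\kappa)\,e_X$. Put $\rho_s:=\Delta_{J_su}/\Delta_{J_sv}$. The three-term Pl\"ucker relation reads
\begin{equation}\label{pl}
\rho_s-\rho_{s-1}=\frac{\Delta_{J_{s-1}\cup J_s}\,\Delta_{(J_{s-1}\cap J_s)uv}}{\Delta_{J_{s-1}v}\,\Delta_{J_sv}}.
\end{equation}
So the classes of $\rho_s$ and of $(1-\rho_{s-1}/\rho_s)^{-1}$ in $V$ are
$$
r_s=(J_su)-(J_sv),\qquad h_s=(J_{s-1}v)+(J_su)-(J_{s-1}\cup J_s)-((J_{s-1}\cap J_s)uv).
$$
Call a configuration {\it positive} if all $\Delta_I>0$. In this case $0<\rho_0<\dots<\rho_m$. Consider the following function of a positive configuration, and the following symbol:
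\begin{align}
\cF_n&:=\sum_\kappa\sgn(\kappa)\int_{0<t_m<\dots<t_1<\rho_0}\log t_m\;\prod_{s=1}^m\frac{dt_s}{\rho_s-t_s},\qquad \cF_1:=\log\rho_0,\label{Fn}\\
\Phi_n&:=\sum_\kappa\sgn(\kappa)\sum_{s=0}^m h_1\otimes\dots\otimes h_s\otimes r_s\otimes h_{s+1}\otimes\dots\otimes h_m.\label{Phin}
\end{align}
They go back to \cite{CGR} and \cite{MR}, see Section \ref{history}. The map $A_i$ preserves positivity. So does $B_i$, once the signs of the first $i-1$ vectors are changed, which we always do when evaluating $\cF_n$.

\begin{theorem}\label{T1}
The symbol of $\cF_n$ is $\Phi_n$. It lies in $\cC_n(G_n^n)$, and $A^*\Phi_n=B^*\Phi_n=0$. On positive configurations both equations hold with zero constants: $A^*\cF_n=B^*\cF_n=0$. Finally, setting $\varepsilon_n:=(-1)^{n(n-1)/2}$,
\begin{equation}\label{alt}
\Alt_{2n}\Phi_n=\varepsilon_n\,2n(2n-1)\,(n-1)!^2\;{\rm I}_n.
\end{equation}
\end{theorem}

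{\bf Example}. For $n=2$ we get a form of the five-term relation, satisfied by
$$
\cF_2=-{\rm Li}_2(r)-\log\frac{\Delta_{12}}{\Delta_{13}}\log(1-r),\qquad r=\frac{\Delta_{12}\Delta_{34}}{\Delta_{13}\Delta_{24}}.
$$

Separation and integrability alone already force formula (\ref{Phin}).

\begin{theorem}\label{T2}
For all $n,p,q\geq1$ the group $\cC_n(G_p^q)$ is generated by the pull backs of $\Phi_n$ under compositions of the maps $A_i$, $B_j$. The relations between these generators are generated by the pull backs of the equations $A^*\Phi_n=0$ and $B^*\Phi_n=0$. In particular $\cC_n(G_n^n)=\Z\,\Phi_n$, and $\cC_n(G_p^q)=0$ if $\min(p,q)<n$.
\end{theorem}

\subsection{The bi-Grassmannian cocycle}

Fix $n\geq2$. Given a composition $\ba=(a_1,\dots,a_j)$ of $n$, let
$$
\cC_\ba\subset\cC_{a_1}\otimes\dots\otimes\cC_{a_j}\subset V^{\otimes n}
$$
be the subgroup of separated symbols. We stress that letters from different factors are also required to be separated. Let $\cC^j$ be the direct sum of the groups $\cC_\ba$ over the compositions with $j$ parts. It is zero unless $1\leq j\leq n$. Let $\nu$ be the reduced deconcatenation coproduct, and $\nu_i$ its action on the $i$-th factor. Then $\delta:=\sum_i(-1)^{i-1}\nu_i$ is the cobar differential $\cC^j\to\cC^{j+1}$. It commutes with $A^*$ and $B^*$.

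A {\it separated bi-Grassmannian cocycle} of weight $n$ is a collection
\begin{equation}\label{coc}
c_p^q\in\cC^{2n+1-p-q}(G_p^q),\qquad c_p^q=0\ \mbox{ for }p<n,\qquad \delta c_p^q=A^*c_p^{q-1}+B^*c_{p-1}^q.
\end{equation}
It is a {\it coboundary} if $c_p^q=\delta b_p^q+A^*b_p^{q-1}+B^*b_{p-1}^q$ for some $b_p^q\in\cC^{2n-p-q}(G_p^q)$ vanishing for $p<n$. Here is our main result. On $G_n^1$ we write $\Delta_{\widehat\imath}$ for the determinant omitting the $i$-th vector.

\begin{theorem}\label{T3}
Let $n\geq2$.
\begin{enumerate}
\item There is a separated bi-Grassmannian cocycle $c$ of weight $n$ with
$$
c_n^n=\Phi_n,\qquad
c_n^1=\pm\,\frac{\Delta_{\widehat{n+1}}}{\Delta_{\widehat n}}\otimes\frac{\Delta_{\widehat n}}{\Delta_{\widehat{n-1}}}\otimes\dots\otimes\frac{\Delta_{\widehat2}}{\Delta_{\widehat1}}.
$$
\item Separated cocycles modulo coboundaries form an infinite cyclic group, generated by $c$.
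\item If $n\geq4$, every separated cocycle with $c_n^n=\Phi_n$ has $c_{n+1}^{n-2}\neq0$.
\item The cocycle $c$ lifts to a cocycle with values in the cobar complexes of the Hopf algebras of framed Hodge-Tate variations at the generic points of the spaces $G_p^q$.
\end{enumerate}
\end{theorem}

In part 4 we do not divide by constant variations. Now let ${\bf L}_\bullet$ be the Lie coalgebra of all integrable symbols with rational coefficients, modulo shuffle products.

\begin{corollary}\label{cor}
For every $n\geq2$ there are skew-symmetric elements ${\rm I}(n)_p^q\in\Lambda^{2n+1-p-q}{\bf L}_\bullet(G_p^q)$ of weight $n$, zero for $p<n$, which satisfy the cocycle equation in {\rm(\ref{coc})}, and such that
$$
{\rm I}(n)_n^n={\rm I}_n,\qquad
{\rm I}(n)_n^1=\pm\frac1{n!}\binom{2n-2}{n-1}\Alt_{n+1}\bigl(\Delta_{\widehat1}\wedge\dots\wedge\Delta_{\widehat n}\bigr).
$$
\end{corollary}

Apart from sign conventions and the numerical factor, this is Conjecture 4.4 of \cite{G}. There the factor is $1$. Ours is $\pm1$ for $n\leq3$, and $\pm5/6$ for $n=4$. We do not prove that the factor is the same for every cocycle in $\Lambda^\bullet{\bf L}_\bullet$.

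The components $c_n^n$, $c_n^{n-1}$ and $c_n^1$ are given by closed formulas. The others are obtained recursively, by solving finite systems of linear equations over $\Z$.

\subsection{Earlier work on the problem}\label{history}

\paragraph{The function.}
Charlton, Gangl and Radchenko \cite[Section 3]{CGR} introduced the coordinates $\rho_s$ and expressed the Aomoto and Grassmannian polylogarithms by iterated integrals in them. Formula (\ref{alt}) is equivalent to their formula. They also noticed that partial skew-symmetrizations like (\ref{Fn}) have symbols in Pl\"ucker coordinates. The cluster Grassmannian polylogarithm is due to Matveiakin and Rudenko \cite[Section 1.5]{MR}. Kupers, Rudenko and Sierra \cite[Section 1.2]{KRS}, working modulo products, identified it with a cocycle representing a nonzero multiple of the Borel class. So we claim no novelty for the function, for its cluster property, or for its functional equations modulo products. We prove Theorem \ref{T1} in full since we need the exact identities.

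\paragraph{The classification.}
Matveiakin and Rudenko \cite{MR} classified, modulo products, the cluster integrable symbols on the Grassmannians of $2$-planes. Theorem \ref{T2} imposes a stronger separation condition, and covers all Grassmannians.

\paragraph{The cocycle.}
Multivalued analytic Grassmannian cocycles were proposed in \cite{BMS} and constructed in \cite{HM}. The bi-Grassmannian was used in \cite{G4} to produce Chern classes. Motivic cocycles on it were found in weight $3$ in \cite{G1} and in weight $4$ in \cite{G3}, \cite{GR}. Their relation to cluster structures is developed for $n\leq4$ in \cite{GR}, and for $n=2$ and other groups in \cite{GK}. We do not know of a published motivic or cluster bi-Grassmannian cocycle of weight $n\geq5$. Part 3 of Theorem \ref{T3} confirms, for separated cocycles, the expectation of \cite[Section 1.2]{G} that the rows $p>n$ are needed when $n>3$.

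\paragraph{Plan of the paper.}
Section 2 derives the identities satisfied by $\Phi_n$ from two anticommuting operators. In Section 3 we identify separated symbols with cycles in a cubical complex, and deduce Theorem \ref{T2} and a vanishing theorem. The key point there is Lemma \ref{link}. The cocycle is constructed in Section 4. In Section 5 we pass from symbols to functions and to Hodge-Tate variations.

\section{Properties of the cluster $n$-logarithm}

\subsection{An operator formula}

\paragraph{Faces of the cube.}
A {\it face} $f=[S|U]$ is a pair of disjoint subsets of $X$. We always put $T=S\cup U$. The {\it vertices} of $f$ are the sets $I$ with $S\subset I\subset T$, and its dimension is $|U|$. We write $[S|e_U]=[S|U]$ and extend by linearity. Let $\iota_x$ be the odd derivation of $\Lambda(X)$ dual to $x$, and $\iota_Y=\sum_{x\in Y}\iota_x$. There are two anticommuting differentials
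$$
\partial'[S|\xi]=\sum_x\,[S|\iota_x\xi],\qquad \partial''[S|\xi]=\sum_x\,[Sx|\iota_x\xi].
$$
Given $p$, let $Q_a$ be the free abelian group on the faces with $|S|=p-a$, $|U|=2a$. Such a face determines a map $G_p^q\to G_a^a$: project the vectors of $U$ along those of $S$. Denote by $\Phi[S|U]$ the pull back of $\Phi_a$. It is obtained by adjoining $S$ to each letter, so all its letters are vertices of the face. In the same way we pull back the symbol
$$
\Psi_m:=\sum_\kappa\sgn(\kappa)\,h_1\otimes\dots\otimes h_m
$$
from $G_{m+1}^{m+1}$. It is, up to sign, the symbol of the Aomoto $m$-logarithm. We get maps $\Phi:Q_a\to V^{\otimes a}$ and $\Psi:Q_{a+1}\to V^{\otimes a}$.

\paragraph{The operator $K$.}
The next construction is modelled on the Gauss-Manin connection of the Aomoto-Gelfand hypergeometric integrals \cite{AK}. Take parameters $\alpha_x,\beta_x$, put $\lambda_x=\alpha_x\beta_x$, and set
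$$
E=\sum_x\alpha_x\,x\wedge,\qquad F=\sum_x\beta_x\iota_x,\qquad K=EF.
$$
Let $P_I$ be the coordinate projector of $\Lambda^p(X)$ onto $e_I$, and
$$
\Gamma_k:=\sum_{I_1,\dots,I_k}KP_{I_k}K\cdots KP_{I_1}K\cdot(I_1)\otimes\dots\otimes(I_k).
$$
Each factor $K$ removes an element $x$ with the weight $\beta_x$ and inserts an element $y$ with the weight $\alpha_y$. So for $\xi=\pm e_I$ and $\zeta=\pm e_J$ the coefficient of $\zeta$ in $\Gamma_k\xi$ has the form
$$
\prod_{y\in J\setminus I}\alpha_y\prod_{x\in I\setminus J}\beta_x\cdot g_k(\xi;\zeta),
$$
where $g_k(\xi;\zeta)$ is a homogeneous polynomial in $\lambda$ of degree $k+1-|I\setminus J|$. We restrict it to the hyperplane $\sum\lambda_x=0$. There $EF+FE=0$, and hence
\begin{equation}\label{KK}
KF=EK=FK=KE=0.
\end{equation}
Suppose $z$ occurs in neither $\xi$ nor $\zeta$. Then at $\lambda_z=0$ the polynomials $g_k(\xi;\zeta)$ and $g_k(z\xi;z\zeta)$ are the pull backs, under $A_z$ and $B_z$ respectively, of the polynomial $g_k(\xi;\zeta)$ for $X-z$. To see this, put $\alpha_z=\beta_z=0$. We denote by $1_x$ the coordinate vectors in the $\lambda$-space.

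\begin{lemma}\label{op}
Let $X=LuvM$ and $p=n=m+1$. Then
$$
\Psi_m=\varepsilon_n\,g_m(e_{Lu};e_{vM}),\qquad \Phi_n=\varepsilon_n\,g_n(e_{Lu};e_{vM})\big|_{\lambda=1_u-1_v}.
$$
The symbol $\Phi_n$ is separated.
\end{lemma}

\pf Let $E_0=\sum_{y\in M}y\wedge$ and $F_0=\iota_L$. Choose the parameters so that
$$
E=E_0+(v+tu)\wedge,\qquad F=F_0+\iota_u-t\iota_v.
$$
Then $\lambda=t(1_u-1_v)$. Below $\theta$ and $\theta_i$ lie in $\Lambda(LM)$. Let $\pr$ send $v\theta+u\theta_1+\theta_2+uv\theta_3$ to $\theta$. It is injective on $\ker E\cap\ker F$. Indeed, if $\theta=0$, the $v$-components of the two equations give $\theta_2=\theta_3=0$, and then the $uv$-component of the first gives $\theta_1=0$. Put
$$
Y\theta:=K(u\theta)=v\theta+u(t+E_0F_0)\theta+E_0\theta+uvF_0\theta.
$$
Since $\pr Y={\rm Id}$, it follows that $K=Y\pr K$. Next,
$$
\pr K(v\theta)=(E_0F_0-t)\theta,\quad \pr K(u\theta)=\theta,\quad \pr K\theta=F_0\theta,\quad \pr K(uv\theta)=-E_0\theta.
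$$
Therefore $\pr\Gamma_k(u\theta)=R^k\theta$, where the operator $R=\sum_I\pr KP_IY\cdot(I)$ is given by
$$
R\,e_J=t\,e_J\cdot\bigl((Ju)-(Jv)\bigr)+\sum_{x\in L,\,y\in M}y\,\iota_xe_J\cdot\bigl((Jv)+(J'u)-(J\cup J')-((J\cap J')uv)\bigr),
$$
with $J'=J-x+y$. Expanding $R^m$ and $R^{m+1}$ we get the sums defining $\Psi_m$ and $t\Phi_n$. The signs agree if we start from the decreasing product of $Lu$, which is $\varepsilon_ne_{Lu}$.

With our choice of parameters, the elements of $L$ are never inserted, and those of $M$ are never removed. The power of $t$ counts the insertions of $u$ and the removals of $v$, and for $\Phi_n$ it equals one. If $v$ is never removed, then $I_s\setminus I_{s'}\subset Lu$ and $I_{s'}\setminus I_s\subset uvM$ for $s<s'$. If $u$ is never inserted, these two sets lie in $Luv$ and $vM$. Since they are disjoint, $I_s\prec I_{s'}$ in both cases.
\epf

\subsection{The functional equations}

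For a face $[S|U]$ of even dimension, let $\partial'_-,\partial''_-$ be the parts of $\partial',\partial''$ in which $x$ runs over the lower half of $U$, and $\partial'_+,\partial''_+$ the remaining parts. In a composition, the halves always refer to the initial face.

\begin{proposition}\label{fe}
One has $\Phi\partial'=0$ and $\Phi\partial''=0$, that is, $A^*\Phi_n=B^*\Phi_n=0$. Moreover,
\begin{equation}\label{ao}
\Psi=\Phi\,\partial'_-\partial''_-=\Phi\,\partial'_+\partial''_+\qquad\mbox{on }Q_{n+1},\ n\geq1.
\end{equation}
\end{proposition}

\pf Write $g=g_n$. Let $X=[1,2n+1]$ and $w=n+1$. Let $\xi_z,\zeta_z$ be the increasing products of the lower and the upper half of $X-z$. Consider the linear forms in $\lambda$
$$
\varphi_z=(-1)^{z-1}g(\xi_z;\zeta_z)\ \ \mbox{if }p=n,\qquad \varphi_z=(-1)^{z-1}g(z\xi_z;z\zeta_z)\ \ \mbox{if }p=n+1.
$$
In both cases
$$
\sum_{z\leq w}\varphi_z=0,\qquad \sum_{z\geq w}\varphi_z=0.
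$$
Indeed, up to monomial factors these sums are matrix elements of $\Gamma_nF$ and $E\Gamma_n$ if $p=n$, and of $F\Gamma_n$ and $\Gamma_nE$ if $p=n+1$. They vanish by (\ref{KK}). By Lemma \ref{op}, the symbol $\varepsilon_nA^*\Phi_n$, respectively $\varepsilon_nB^*\Phi_n$, is equal to
\begin{multline*}
\sum_{z<w}\varphi_z(1_w-1_{w+1})+\varphi_w(1_{w-1}-1_{w+1})+\sum_{z>w}\varphi_z(1_{w-1}-1_w)\\
=\sum_{z\leq w}\varphi_z(1_w-1_{w+1})+\sum_{z\geq w}\varphi_z(1_{w-1}-1_w)=0.
\end{multline*}

Now let $p=q=n+1$, and write $e_X=\xi v\zeta$ as an increasing product with $\deg\xi=n+1$. Evaluate everything at $\lambda=1_v-1_{v+1}$, and let $z,z'$ run over the factors of $\xi$. The coefficient of $\zeta$ in $F\Gamma_n\xi=0$ gives
$$
g(\xi;v\zeta)=-\sum_zg(z\,\iota_z\xi;z\zeta).
$$
After the projection along $l_z$, the identity $\Gamma_nF\bigl((\iota_z\xi)v\bigr)=0$ gives
$$
(-1)^ng(z\,\iota_z\xi;z\zeta)=-\sum_{z'}g\bigl(z(\iota_{z'}\iota_z\xi)v;z\zeta\bigr)=-\varepsilon_n\sum_{z'}\Phi[z|(\iota_{z'}\iota_z\xi)v\zeta].
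$$
Since $\varepsilon_{n+1}=(-1)^n\varepsilon_n$, we get the first equality in (\ref{ao}). The second holds because, modulo the images of $\partial'$ and $\partial''$,
$$
\partial'_-\partial''_-\equiv-\partial'_+\partial''_-=\partial''_-\partial'_+\equiv-\partial''_+\partial'_+=\partial'_+\partial''_+.
$$
\epf

\subsection{The coproduct}

Let $\eta=\pm e_{LM}$. A {\it splitting} is a pair of decompositions $L=L_1\sqcup L_2$, $M=M_1\sqcup M_2$. For each splitting we write $\eta=\eta_1\eta_2$ with $\eta_i=\pm e_{L_iM_i}$. It is {\it even} if $|M_1|=|L_1|$, and {\it odd} if $|M_1|=|L_1|+1$. Cutting the paths in (\ref{Phin}) at the set $L_2M_1$ we get
\begin{equation}\label{cop}
\nu\,\Phi[\emptyset|uv\eta]=\sum_{\rm even}\Bigl(\Psi[L_2|uv\eta_1]\otimes\Phi[M_1|uv\eta_2]+\Phi[L_2|uv\eta_1]\otimes\Psi[M_1|uv\eta_2]\Bigr),
\end{equation}
where the terms containing $\Psi_0$ are omitted.

By (\ref{cop}) and (\ref{ao}), the span of the symbols $\Phi f$ is closed under deconcatenation. The image of $\Phi_2=r_0\otimes h_1+h_1\otimes r_1$ in $K_2$ is $-\{\rho_0/\rho_1,1-\rho_0/\rho_1\}=0$. Hence $\Phi_n$ is integrable, and so $\Phi_n\in\cC_n(G_n^n)$.

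\paragraph{The second component of the cocycle.}
For a set $LwM$ with $L<w<M$ and $|L|=|M|=n-1$, put
\begin{equation}\label{gam}
\gamma[w\eta]:=\sum_{\rm odd}\Phi[L_2|w\eta_1]\otimes\Phi[M_1|w\eta_2].
\end{equation}
This is a cup square of $\Phi$ for a diagonal of the hypersimplex of the kind constructed in \cite{FS}. If $I$ and $J$ are letters of the first and the second factor, then $I\setminus J\subset Lw$ and $J\setminus I\subset wM$. So $\gamma:=\gamma[e_{LwM}]$ lies in $\cC^2(G_n^{n-1})$.

\begin{proposition}\label{second}
One has $\nu\Phi_n=A^*\gamma$.
\end{proposition}

\pf Write $e_X=uv\eta$, and put $\iota_-=\iota_{Lu}$, $\iota_+=\iota_{vM}$. Then $A^*\gamma=\gamma[\iota_-e_X]+\gamma[\iota_+e_X]$. Given a splitting, abbreviate $\Phi[L_2|\theta_1]\otimes\Phi[M_1|\theta_2]$ to $\langle\theta_1,\theta_2\rangle$. Set
$$
\Theta_-=-\sum_{\rm even}\Phi[L_2u|v\,\iota_L\eta_1]\otimes\Phi[M_1|uv\eta_2],\qquad
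\Theta_+=\sum_{\rm even}\Phi[L_2|uv\eta_1]\otimes\Phi[M_1v|u\,\iota_M\eta_2].
$$

The middle element of every monomial of $\iota_-e_X=v(\eta-u\,\iota_L\eta)$ is $v$. In applying (\ref{gam}) to $u\,\iota_x\eta$, we count the deleted element $x$ as a member of $L_1$. The resulting splitting of $\eta$ is odd if $u$ goes to the first factor, and even if it goes to the second. We treat $\iota_+e_X=-u(\eta-v\,\iota_M\eta)$ likewise, counting the deleted element as a member of $M_2$. This gives
$$
\gamma[\iota_-e_X]=\sum_{\rm odd}\langle\iota_-(uv\eta_1),v\eta_2\rangle+\Theta_-,\qquad
\gamma[\iota_+e_X]=\sum_{\rm odd}\langle u\eta_1,\iota_+(uv\eta_2)\rangle+\Theta_+.
$$

Substitute $\Psi=\Phi\partial'_-\partial''_-$ in the first term of (\ref{cop}), and $\Psi=\Phi\partial'_+\partial''_+$ in the second. The terms where $\partial''$ acts on $u$ or $v$ give $\Theta_-$ and $\Theta_+$. In the other terms $\partial''$ moves an element from $L_1$ to $L_2$, or from $M_2$ to $M_1$, and the splitting becomes odd. Thus
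$$
\nu\Phi_n=\Theta_-+\Theta_+-\sum_{\rm odd}\langle\iota_-(uv\eta_1),uv\,\iota_L\eta_2\rangle+\sum_{\rm odd}\langle uv\,\iota_M\eta_1,\iota_+(uv\eta_2)\rangle.
$$
Subtracting, we find
$$
A^*\gamma-\nu\Phi_n=\sum_{\rm odd}\Bigl(\langle\iota_-(uv\eta_1),\iota_-(uv\eta_2)\rangle-\langle\iota_+(uv\eta_1),\iota_+(uv\eta_2)\rangle\Bigr).
$$
Since $\Phi\partial'=0$, we may replace $\iota_-$ by $-\iota_+$ in each factor. So every summand vanishes.
\epf

\section{Separated symbols and cycles in the cube}

\subsection{The cycle of a separated symbol}

We use the following {\it symmetry}: replace every subset of $X$ by its complement, and reverse the order of $X$. It preserves the relation $\prec$, and interchanges $\partial'$ and $\partial''$.

Let $Z\in\cC_n(G_p^q)$, and let $z(I_1,\dots,I_n)$ be its coefficients. If $I_{s+1}=I_s-x+y$ with $x\neq y$, we say that the word makes the {\it step} $x\to y$. When the first letter is understood, we describe a word by its steps.

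\begin{lemma}\label{loc}
{\rm a)} Two consecutive letters in a word of $Z$ are equal or differ by a step.

{\rm b)} Fix all letters but two consecutive ones. For any $J$ and $x\in J$,
$$
\sum_{y\notin J}z(\dots,J-x+y,J,\dots)=\sum_{y\notin J}z(\dots,J,J-x+y,\dots).
$$
The same holds if $y\notin J$ is fixed and the sums are over $x\in J$.

{\rm c)} Suppose that consecutive steps $x\to y$, $x'\to y'$ involve four distinct elements. Then the coefficient changes sign if we interchange $x$ with $x'$, or $y$ with $y'$.
\end{lemma}

\pf Put $k(I,J)=z(\dots,I,J,\dots)-z(\dots,J,I,\dots)$. Integrability implies that $\sum k(I,J)\,d\log\Delta_I\wedge d\log\Delta_J=0$ on the space of $p\times N$ matrices. Taking the residue, we see that $\prod_{I\neq J}\Delta_I^{k(I,J)}$ is a nonzero constant on the irreducible hypersurface $\Delta_J=0$.

If $|I\setminus J|\geq2$, there is a matrix whose only vanishing maximal minors are $\Delta_I$ and $\Delta_J$. Namely, take two distinct hyperplanes, put the vectors of $I$ in the first and those of $J$ in the second, and make the vectors otherwise generic. Hence $k(I,J)=0$. The relations $I\prec J$ and $J\prec I$ cannot both hold, so a) follows. The invariance of the product under the rescaling of $l_y$ gives $\sum_xk(J-x+y,J)=0$. Given this, the invariance under the rescaling of $l_x$ gives $\sum_yk(J-x+y,J)=0$. This is b).

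In c), let $H,I,J$ be the three letters. Apply b) to the last two places and to $y'\in J$. The right hand side vanishes by a), since $|H\setminus J|=2$. On the left, a) leaves only the letters $J-y'+x'$ and $J-y'+x$. This proves the claim for $x,x'$. Statements a) and b) are invariant under the symmetry, which gives the claim for $y,y'$.
\epf

Call a word of weight $n$ {\it geodesic} if it makes $n-1$ steps $x_s\to y_s$ involving $2n-2$ distinct elements. If it is separated, all $x_s$ are less than all $y_t$. Define $\pi Z\in Q_{n-1}$ as follows. If all $x_s$ are less than all $y_t$, the coefficient of $[S|x_1y_1\cdots x_{n-1}y_{n-1}]$ in $\pi Z$ is the coefficient in $Z$ of the word which starts at $Sx_1\dots x_{n-1}$ and makes the steps $x_s\to y_s$. This is well defined by Lemma \ref{loc}c). For $n=1$ the map $\pi$ is the inclusion $V\subset W=Q_0$.

\begin{proposition}\label{pi}
The map $\pi:\cC_n\to Q_{n-1}$ is injective, and $\partial'\pi=\partial''\pi=0$.
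\end{proposition}

\pf Let $n\geq2$, and put $k=n-2$. Consider a face $[S|w\,x_1y_1\cdots x_ky_k]$ with $x_s<w<y_s$ for all $s$. Its coefficient in $\partial'\pi Z$ is
\begin{equation}\label{bd}
\sum_tz(t\to w,x_1\to y_1,\dots,x_k\to y_k)-\sum_tz(x_1\to y_1,\dots,x_k\to y_k,w\to t).
\end{equation}
The conditions $t<w$ in the first sum and $t>w$ in the second may be dropped, since $Z$ is separated. If $k=0$, then (\ref{bd}) vanishes by Lemma \ref{loc}b). If $k>0$, apply b) to the first two letters in the first sum, and to the last two in the second. By a), one term survives in each case, and (\ref{bd}) becomes
$$
z(w\to y_1,x_1\to w,x_2\to y_2,\dots)-z(\dots,x_{k-1}\to y_{k-1},w\to y_k,x_k\to w).
$$
Two applications of c) replace the steps $w\to y_s$, $x_s\to w$, $x_{s+1}\to y_{s+1}$ by the steps $x_s\to y_s$, $w\to y_{s+1}$, $x_{s+1}\to w$ without changing the coefficient. So the difference is zero. Thus $\partial'\pi Z=0$, and by the symmetry $\partial''\pi Z=0$.

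We prove injectivity by induction. Suppose $\pi Z=0$, so that $Z$ has no geodesic words. Write $Z=\sum_IZ_I\otimes(I)$, where $Z_I\in\cC_{n-1}$. If $n=2$, then $Z_I$ is a multiple of $(I)$ lying in $V$, so it is zero.

Let $n\geq3$, and let $[S|U]$ occur in $\pi Z_I$. The corresponding geodesic word, followed by $(I)$, occurs in $Z$ and is not geodesic. By a) this means that $S\subset I$ or $I\subset T$. Observe that an element of $\Lambda(X)$ which is divisible by some $x\in X$ and killed by $\iota_X$ is zero. Fix $S\not\subset I$. All faces of $\pi Z_I$ with this $S$ have $U\supset I\setminus S\neq\emptyset$, and their sum is a $\partial'$-cycle. So there are no such faces. Now fix $T$. All faces with this $T$ have $S\subset I$, so $U\supset T\setminus I$, which is nonempty because $|T|>p$. Their sum is a $\partial''$-cycle, so it is zero as well. Hence $\pi Z_I=0$, and $Z_I=0$.
\epf

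\subsection{Separated tuples of faces}

For two faces, write $f\prec f'$ if
$$
z\leq z'\qquad\mbox{for all }z\in T\setminus S',\ z'\in T'\setminus S.
$$
This relation passes to subfaces, and for vertices it is the previous one. A tuple $(f_1,\dots,f_j)$ is {\it separated} if $f_s\prec f_t$ for all $s<t$.

Fix $i$, and a separated tuple of faces $f_s$, $s\neq i$. The faces $f_i$ which complete it to a separated tuple form a subcomplex $\cX$ of the cube. It contains the vertices $\emptyset$ and $X$. Let $\cX_{\geq\sigma}$ and $\cX_{\leq\tau}$ be its subcomplexes given by $|S|\geq\sigma$ and by $|T|\leq\tau$. We denote by $\widetilde C$ the augmented chain complex, with the differential $\partial=\partial'-\partial''$.

\begin{lemma}\label{link}
The complexes $\widetilde C(\cX_{\geq\sigma})$, $\sigma\leq N$, and $\widetilde C(\cX_{\leq\tau})$, $\tau\geq0$, are acyclic.
\end{lemma}

\pf Let $I\neq X$ be a vertex of $\cX$. A face $[I|U]$ lies in $\cX$ if and only if every $z\in U$ satisfies the conditions
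\begin{align*}
&z\in S_s\quad\mbox{or}\quad z\geq z'\ \mbox{ for all }z'\in T_s\setminus I&&(s<i),\\
&z\in S_t\quad\mbox{or}\quad z\leq z'\ \mbox{ for all }z'\in T_t\setminus I&&(t>i).
\end{align*}
We claim that some $z\notin I$ satisfies them. The largest element of $X\setminus I$ satisfies the conditions for all $s<i$. Let $z$ be the least element of $X\setminus I$ which does.

Suppose that $z$ fails the condition for some $t>i$. Then $z\notin S_t$, and $T_t\setminus I$ has elements less than $z$. Let $z'$ be the largest of them. By the choice of $z$, the element $z'$ fails the condition for some $s<i$. So $z'\notin S_s$, and $z'<z'':=\max(T_s\setminus I)$. Since $z'\in T_t\setminus S_s$ and $f_s\prec f_t$, every element of $T_s$ greater than $z'$ lies in $S_t$. Therefore $z''\in S_t$ and $z\notin T_s$. As $z$ satisfies the condition for $s$, we get $z>z''$. Thus $z''\in T_t\setminus I$ and $z'<z''<z$, contrary to the choice of $z'$.

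So the faces $[I|U]$ of $\cX$ span the exterior algebra of a nonempty set, which is acyclic for $\partial'$. Hence $\widetilde C(\cX_{\geq\sigma})/\widetilde C(\cX_{\geq\sigma+1})$ is acyclic for $\sigma<N$, while $\cX_{\geq N}$ is a point. The second claim follows by the symmetry.
\epf

\paragraph{An exact complex.}
The following complex imitates the one which computes Bott-Chern cohomology in \cite{S}. Let $a\geq1$ and $N\geq p$. Put $\sigma=p-a+1$, $\tau=p+a-1$. Call a face {\it inner} if $|S|\geq\sigma$ and $|T|\leq\tau$, and {\it outer} if $|S|<\sigma$ and $|T|>\tau$. Inner faces have dimension at most $2a-2$, and outer faces at least $2a$. There is an exact sequence of complexes
$$
0\to\widetilde C(\mbox{inner faces of }\cX)\to\widetilde C(\cX_{\geq\sigma})\oplus\widetilde C(\cX_{\leq\tau})\to\widetilde C(\cX)\to C(\mbox{outer faces of }\cX)\to0,
$$
which defines the differential on its last term. By Lemma \ref{link} the middle terms are acyclic. So the homology of the outer complex in dimension $k+2$ is isomorphic to that of the inner complex in dimension $k$. Both vanish unless $k=2a-2$, and in that case the isomorphism is induced by $\pm\partial'\partial''$. Splicing the two complexes, we get an exact complex
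\begin{equation}\label{sch}
\dots\longrightarrow\Sigma_a^{-2}\longrightarrow\Sigma_a^{-1}\stackrel{\partial'\partial''}{\longrightarrow}\Sigma_a^0\longrightarrow\Sigma_a^1\longrightarrow\dots\longrightarrow\Sigma_a^{2a-1}=\Z\longrightarrow0.
\end{equation}
The outer faces sit in negative degrees, and an inner face has degree $2a-2-|U|$. We regard the generator of $\Sigma_a^{2a-1}$ as an {\it empty face}, with $T=\emptyset$, subject to no separation condition. If $\cX$ is the whole cube, then $\Sigma_a^{-1}=Q_a$ and $\Sigma_a^0=Q_{a-1}$.

Take the tensor product of the complexes (\ref{sch}) of the whole cube for $a=a_1,\dots,a_j$. Let $\Sigma_\ba$ be its subgroup spanned by the separated tuples. It is a bounded multicomplex, and we have just shown that each of its differentials $d_1,\dots,d_j$ is exact. Let $Z_\ba$ be their common kernel in degree $(0,\dots,0)$.

\begin{lemma}\label{multi}
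One has $Z_\ba=d_1\cdots d_j\,\Sigma_\ba^{-1,\dots,-1}$. The total complex of the part of $\Sigma_\ba$ in which all degrees are nonnegative is a resolution of $Z_\ba$.
\end{lemma}

\pf This holds for any bounded multicomplex with exact differentials. The kernel of $d_1$ in first degree $0$ is the image of $d_1$, and has a finite resolution by the parts of first degree $0,1,2,\dots$ Hence $d_2,\dots,d_j$ are exact on this kernel. Apply induction on $j$ to it.
\epf

\paragraph{Proof of Theorem \ref{T2}.}
By Proposition \ref{pi}, the map $\pi$ embeds $\cC_n$ in $Z_{(n)}=\partial'\partial''Q_n$. We claim that
\begin{equation}\label{piphi}
\pi\Phi=\partial'\partial''.
\end{equation}
It suffices to check this on $G_n^n$. There $Q_n$ is generated by $[\emptyset|uv\eta]$, so the two sides are proportional. Look at the words of (\ref{Phin}) all of whose letters contain $u$ and omit $v$. The geodesic ones are $\sgn(\kappa)\,(J_0u)\otimes\dots\otimes(J_mu)$. So the coefficient of $[u|\eta]$ is $1$ on both sides.

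By (\ref{piphi}), the map $\Phi:Q_n\to\cC_n$ is onto, and its kernel is that of $\partial'\partial''$. By the exactness of (\ref{sch}), this kernel is spanned by the elements $\partial'f$ and $\partial''f$ which lie in $Q_n$. These are the pull backs of the two equations.
\epf

\begin{proposition}\label{span}
The map $\pi^{\otimes j}$ is an isomorphism $\cC_\ba\to Z_\ba$. The group $\cC_\ba$ is spanned by the symbols $\Phi f_1\otimes\dots\otimes\Phi f_j$ with $(f_1,\dots,f_j)$ separated.
\end{proposition}

\pf The map is injective, since all groups involved are free. Its image is killed by all $d_i$. Let $(f_1,\dots,f_j)$ occur in the image of $Z\in\cC_\ba$. Every $p$-element vertex of $f_s$ lies on one of the separated geodesic words of $f_s$, and every concatenation of such words occurs in $Z$. So $I\prec I'$ for all $p$-element vertices $I$ of $f_s$ and $I'$ of $f_t$, where $s<t$. Given distinct $z\in T_s\setminus S_t$ and $z'\in T_t\setminus S_s$, we can choose them so that $z\in I\setminus I'$ and $z'\in I'\setminus I$. Hence $f_s\prec f_t$, and the image lies in $Z_\ba$.

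Conversely, the symbols in the statement lie in $\cC_\ba$. Their images span $Z_\ba$ by (\ref{piphi}) and Lemma \ref{multi}.
\epf

\subsection{A vanishing theorem}

\begin{theorem}\label{van}
Let $\ba$ be a composition of $n$, and fix $p$. The complex $\cC_\ba(G_p^{N-p})$, $N\geq p$, with the differential $A^*$, is exact in the degrees $N<p+n$.
\end{theorem}

\pf By Proposition \ref{span} and Lemma \ref{multi}, each term has a finite resolution, compatible with the maps $A_i^*$. For each $k\geq0$ consider the complex formed by the $k$-th terms of these resolutions, with the differential $A^*$.

The {\it support} of a tuple of faces is $T_1\cup\dots\cup T_j$. Whether a tuple is separated does not depend on how its support is embedded, preserving the order, in $[1,N]$. Encode such an embedding by a string of $N$ signs, with $\bullet$ on the support and $\circ$ elsewhere. The differential inserts $\circ$ in all places with alternating signs. The complex of all strings with a given number of signs $\bullet$ is acyclic: a contraction deletes the first sign if it is $\circ$, and kills the other strings. Our $k$-th complex is a direct sum of such complexes truncated to $N\geq p$. The truncation changes nothing if the support has at least $p$ elements.

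If $k<n$, then some $f_i$ has degree less than $a_i$. So $|U_i|\geq a_i-1$ and $|T_i|\geq p$. Hence the $k$-th complex is acyclic for $k<n$. The remaining part of the double complex lies in total degrees $N+k\geq p+n$.
\epf

\section{The bi-Grassmannian cocycle}

\subsection{Proof of Theorem \ref{T3}, parts 1--3}

Put $D=A^*+B^*$, and write $c_N$ for the collection of the components $c_p^q$ with $p+q=N$. The cocycle equation becomes $\delta c_N=Dc_{N-1}$. Filtering by $p$ and using Theorem \ref{van}, we get for each $j$:
\begin{equation}\label{ex}
\Bigl(\bigoplus_{p\geq p_0}\cC^j(G_p^{N-p}),\,D\Bigr)\ \mbox{ is exact in the degrees }N<p_0+n.
\end{equation}

\paragraph{Existence.}
Put $c_{2n}=\Phi_n$. Then $Dc_{2n}=0$ by Proposition \ref{fe}. By Proposition \ref{second}, the $D$-cocycle $\delta\Phi_n-D\gamma=-B^*\gamma$ lies in the row $p=n+1$, in degree $2n$. By (\ref{ex}) with $p_0=n+1$, it equals $D\gamma'$ with $\gamma'$ in the rows $p>n$. Put $c_{2n-1}=\gamma+\gamma'$.

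Suppose that $N<2n$ and $Dc_N=\delta c_{N+1}$. Then $D\delta c_N=\delta^2c_{N+1}=0$. By (\ref{ex}) with $p_0=n$, there is $c_{N-1}$ with $Dc_{N-1}=\delta c_N$. The process stops at $c_{n+1}$, since $\cC^{n+1}=0$.

\paragraph{Uniqueness.}
By Theorem \ref{T2}, the component $c_{2n}$ of any separated cocycle is an integer multiple of $\Phi_n$, and that of a coboundary is zero. Suppose that $c_{2n}=0$, and let $c_N$ be the nonzero component with the largest $N$. Then $Dc_N=0$, so $c_N=Db$ by (\ref{ex}). Subtracting the coboundary of $b$ lowers $N$. Repeating this we get part 2.

\paragraph{The last component.}
The $n+1$ letters on $G_n^1$ are linearly ordered by $\prec$, and a face in $Q_1$ is determined by two of them. So there is only one separated tuple of $n$ such faces. By Proposition \ref{span}, $c_n^1$ is an integer multiple of the tensor in part 1. We have to show that this integer is $\pm1$.

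For $1\leq a\leq n$, label the vectors on $G_n^a$ by $[1,n+a]$, and put
$$
I_b=[a,n+a]-b,\qquad \omega_a=(I_n)\otimes(I_{n-1})\otimes\dots\otimes(I_{a+1}).
$$
Take the component of $c_n^a$ of type $(a,1,\dots,1)$, and extract the coefficient of $\omega_a$ in the last $n-a$ places. We get an element of $\cC_a$. If $a<n$, then by Proposition \ref{span} it is a combination of symbols $\Phi f$ with $f\prec I_n$. Any face $f\in Q_a$ has $T=[1,n+a]$ and $|S|=n-a$. Since $n\in T\setminus I_n$, the relation $f\prec I_n$ forces $S=[a,n-1]$. Denote this face by $f_a$. The element is thus $k_a\Phi f_a$ for an integer $k_a$. This is true for $a=n$ as well, with $k_n=1$. The integer we are after is $k_1$. Let us show that $k_{a+1}=\pm k_a$.

Label the vectors on $G_n^{a+1}$ by $[0,n+a]$. In this labelling $\omega_a=(I_n)\otimes\omega_{a+1}$, and $f_{a+1}$ has $S=[a,n-2]$. Choose a geodesic word with $a+1$ letters from $[1,n]$ to $I_n$ whose next to last letter is $I_{n+1}$. Append $\omega_{a+1}$ to it, and call the result $\omega$. By (\ref{piphi}), the first $a$ letters of $\omega$ occur with the coefficient $\pm1$ in $\Phi f_a$, and the first $a+1$ letters occur with the coefficient $\pm1$ in $\Phi f_{a+1}$.

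Compare the coefficients of $\omega$ in the components of type $(a,1,\dots,1)$ of $\delta c_n^{a+1}=A^*c_n^a$. The only label absent from all letters of $\omega$ is $0$, so on the right we get $\pm k_a$. On the left, the type $(a+1,1,\dots,1)$ contributes $\pm k_{a+1}$. A contribution of a type $(a,1,\dots,2,\dots,1)$ requires a face $f\in Q_2$ with vertices $I_b$ and $I_{b-1}$, where $a+2\leq b\leq n$, such that $I_{b+1}\prec f$. Its set $T$ has $n+2$ elements and contains $[a,n+a]$, so it contains some $z<a$. Then $b\in I_{b+1}\setminus S$, $z\in T\setminus I_{b+1}$ and $z<b$, a contradiction. Hence $k_{a+1}=\pm k_a$, and part 1 follows.

\paragraph{The second row.}
If $f\prec f'$, then $|U\cap U'|\leq1$. So $\cC^2(G_n^{n-2})=0$ by Proposition \ref{span}, and $A^*$ is injective on $\cC^2(G_n^{n-1})$ by Theorem \ref{van}. Therefore $c_n^n=\Phi_n$ forces $c_n^{n-1}=\gamma$. Since $c_{n+1}^{n-1}=0$ by Theorem \ref{T2}, we get $A^*c_{n+1}^{n-2}=-B^*\gamma$.

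If $n\geq4$, there is an odd splitting in (\ref{gam}) with elements $x\in L_1$ and $y\in M_2$. The pair of faces
$$
[L_2x\,|\,(L_1-x)M_1]\otimes[M_1y\,|\,L_2(M_2-y)]
$$
occurs in $(\pi\otimes\pi)\gamma$ with the coefficient $\pm1$. Indeed, it can only arise by deleting $w$ in both factors, and then the two sets $T$ determine the splitting. Its two sets $S$ are disjoint. So $\gamma$ contains a word whose letters have no common element. Adjoining a new least element to all these letters, we get a word with the same coefficient in $B^*\gamma$. Thus $B^*\gamma\neq0$, which gives part 3.
\epf

\subsection{Skew-symmetrization}

\paragraph{Proof of (\ref{alt}).}
Consider a word of $\Phi_n$ which is not geodesic. By Lemma \ref{loc}a), at least three elements of $X$ lie either in all its letters or in none. Some transposition of two of them fixes the word, so $\Alt_{2n}$ kills it.

By (\ref{piphi}), a geodesic word of $\Phi_n$ is specified by the element $z$ lying in all its letters, the element $z'$ lying in none, and orderings $x_s$, $y_s$ of the two halves of the rest. There are $2n(2n-1)(n-1)!^2$ such words. The coefficient of each is the sign $\epsilon$ defined by $zz'x_1y_1\cdots x_{n-1}y_{n-1}=\epsilon\,e_X$. For the word in (\ref{In}) the same product is $\varepsilon_ne_X$. So each word contributes $\varepsilon_n{\rm I}_n$.
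\epf

\paragraph{Proof of Corollary \ref{cor}.}
The map $Z_1\otimes\dots\otimes Z_j\mapsto Z_1\wedge\dots\wedge Z_j$ is a morphism of complexes $\cC^\bullet\to\Lambda^\bullet{\bf L}_\bullet$. The projectors $\frac1{N!}\Alt_N$ commute with $\delta$, $A^*$ and $B^*$. Apply both to $c$. By (\ref{alt}), the component $c_n^n$ becomes $\varepsilon_n\binom{2n-2}{n-1}^{-1}{\rm I}_n$. The component $c_n^1$ becomes $\pm\frac1{n!}\Alt_{n+1}(\Delta_{\widehat1}\wedge\dots\wedge\Delta_{\widehat n})$. It remains to multiply by $\varepsilon_n\binom{2n-2}{n-1}$.
\epf

\section{Functions and variations of Hodge-Tate structures}

Let $I(a_0;a_1,\dots,a_k;a_{k+1})$ be the iterated integral of the forms $dt/(t-a_i)$ from $a_0$ to $a_{k+1}$, regularized by $I(0;0;a)=\log a$. Then
\begin{equation}\label{FA}
\begin{split}
\cF_{m+1}&=(-1)^m\sum_\kappa\sgn(\kappa)\,I(0;0,\rho_m,\dots,\rho_1;\rho_0),\\
\cA_m&:=(-1)^m\sum_\kappa\sgn(\kappa)\,I(0;\rho_m,\dots,\rho_1;\rho_0).
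\end{split}
\end{equation}
We define $\cF f$ and $\cA f$ by pull back. In both settings below we prove, by induction on the weight $n$, that the three expressions
\begin{equation}\label{three}
A^*\cF_n,\qquad B^*\cF_n,\qquad \cA_n-\cF\,\partial'_-\partial''_-[\emptyset|e_X]
\end{equation}
vanish. By Theorem \ref{T2} and (\ref{ao}), this means that $\Phi f\mapsto\cF f$ defines a homomorphism $\mu$ on $\cC_n$, and that $\mu(\Psi f)=\cA f$. For $n=1$ all this is the additivity of the logarithm.

\subsection{End of the proof of Theorem \ref{T1}}

Recall the differential equation, in which $d\log0$ is read as $0$:
$$
dI(a_0;a_1,\dots,a_k;a_{k+1})=\sum_{i=1}^kI(a_0;\dots,\widehat a_i,\dots;a_{k+1})\,\bigl(d\log(a_{i+1}-a_i)-d\log(a_{i-1}-a_i)\bigr).
$$
Fix all sets of a path except $J_s$, where $0<s<m$. There remain two choices for $x_s$ and two for $y_s$, and changing either choice changes $\sgn(\kappa)$. By (\ref{pl}), the ratio $(\rho_{s-1}-\rho_s)/(\rho_{s+1}-\rho_s)$ is a product of factors each of which depends on at most one of the two choices. So the product over the four paths is
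\begin{equation}\label{four}
\prod_\kappa\Bigl(\frac{\rho_{s-1}-\rho_s}{\rho_{s+1}-\rho_s}\Bigr)^{\sgn(\kappa)}=1.
\end{equation}
Thus in the differentials of (\ref{FA}) only the terms omitting $0$ or $\rho_m$ survive. They match the terms of $\Phi$ and $\Psi$ ending in $r_m$ and in $h_m$. By the induction hypothesis,
$$
d\cF_n=(\mu\otimes d\log)\Phi_n,\qquad d\cA_n=(\mu\otimes d\log)\Psi_n,
$$
where we view $\Phi_n$ and $\Psi_n$ as elements of $\cC_{n-1}\otimes V$. So the symbol of $\cF_n$ is $\Phi_n$. By Proposition \ref{fe} the expressions (\ref{three}) are constant, since the positive Grassmannian is connected \cite{P}.

To find the constants, take $l_i=(1,z_i,\dots,z_i^{p-1})$ with $z_i=t^i$, and let $t\to+\infty$. For any face and any path,
$$
\frac{\rho_{s-1}}{\rho_s}=\frac{(z_u-z_{x_s})(z_{y_s}-z_v)}{(z_v-z_{x_s})(z_{y_s}-z_u)}=O(t^{-1}),\qquad \log\rho_0=O(\log t).
$$
So for $n\geq2$ every term of (\ref{three}) is $O(t^{-1}\log t)$, and the constants are zero. The other claims of Theorem \ref{T1} were proved in Sections 2 and 4.2.
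\epf

\subsection{Proof of Theorem \ref{T3}, part 4}

Let $\cH_\bullet$ be the Hopf algebra of framed variations of $\Q$-Hodge-Tate structures at the generic point of $G_p^q$, see \cite[Section 3.3]{G}. We use three known facts.

\vskip 2mm
i) Iterated integrals whose arguments are rational functions lift to elements of $\cH_\bullet$, compatibly with dominant maps. In weight one, $I(a_0;a_1;a_2)$ is the class of $(a_2-a_1)/(a_0-a_1)$, with vanishing factors omitted. By \cite{G2}, the coproduct of $I(a_0;a_1,\dots,a_k;a_{k+1})$ is
$$
\sum_{0=i_0<i_1<\dots<i_r<i_{r+1}=k+1}I(a_0;a_{i_1},\dots,a_{i_r};a_{k+1})\otimes\prod_{s=0}^rI(a_{i_s};a_{i_s+1},\dots,a_{i_{s+1}-1};a_{i_{s+1}}).
$$

ii) A primitive element of weight $n\geq2$ is constant. Indeed, it is the class of an extension of $\Q(0)$ by $\Q(n)$, and such extensions are constant by Griffiths transversality.

\vskip 2mm
iii) The dilogarithm satisfies the five-term relation in $\cH_2$ modulo products, see \cite{BGSV}.

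\vskip 2mm
From now on (\ref{FA}) and (\ref{three}) are understood in $\cH_\bullet$.

\begin{lemma}\label{gap}
For $m\geq2$ one has $\sum_\kappa\sgn(\kappa)\,I(\rho_m;\rho_{m-1},\dots,\rho_1;\rho_0)=0$.
\end{lemma}

\pf For $m=2$ this is (\ref{four}). Let $m>2$. Each term of the reduced coproduct has a factor $I(\rho_t;\dots;\rho_s)$ with $2\leq t-s<m$, and its other factors do not depend on the part of the path between $J_s$ and $J_t$. Summing over this part gives zero by induction. So the element is primitive, hence constant. It changes sign when two vectors of $L$ are interchanged, so it is zero.
\epf

For the same reason, the only terms which survive in the coproducts of (\ref{FA}) are those where the subsequence is $\rho_s,\dots,\rho_1$, possibly preceded by $0$. For $\cF_n$ they give formula (\ref{cop}) with $\cF,\cA$ in place of $\Phi,\Psi$. For $\cA_n$ they give, in the same way, the deconcatenation of $\Psi_n$. By the induction hypothesis, the reduced coproducts of $\cF_n$ and $\cA_n$ are therefore $(\mu\otimes\mu)\nu\Phi_n$ and $(\mu\otimes\mu)\nu\Psi_n$. By Proposition \ref{fe} the elements (\ref{three}) are primitive, hence constant for $n\geq2$.

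The elements (\ref{FA}) are skew-symmetric in the vectors of $L$. So interchanging $l_1$ and $l_2$ changes the sign of the third element of (\ref{three}) if $n\geq2$, and of the first two if $n\geq3$. In these cases the constants vanish.

It remains to treat the first two elements for $n=2$. Modulo products, $\cF_2$ is minus the dilogarithm of a cross-ratio. So both elements are five-term sums: for $B^*\cF_2$, use the conic through the five points. By iii) they are sums of products of elements of $\cH_1$. The reduced coproduct is injective on such sums, so both are zero.

We have obtained a morphism of coalgebras $\mu:\cC_\bullet(G_p^q)\to\cH_\bullet$ which commutes with all $A_i^*$ and $B_j^*$, and sends a ratio of determinants to its class in $\cH_1$. In particular the symbol of $\mu(Z)$ is $Z$. Applying $\mu$ to every factor of the cocycle $c$ gives the required lift.
\epf

\end{document}
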